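# Computing all eigenvalues of a sparse matrix faster than matrix multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute all eigenvalues of an arbitrary $n\times n$ matrix with $m$ nonzero entries, $n\le m\le n^{\omega-1}$, to backward error $\varepsilon$ in
$$n^2\,m^{(\omega-2)/(\omega-1)}\operatorname{polylog}(n/\varepsilon)$$
bit operations. For $m=O(n)$ and inverse-polynomial accuracy, this is $n^{11/5+o(1)}$ with current matrix multiplication and $\tilde O(n^{5/2})$ with classical matrix multiplication. To our knowledge the best previous bound was the dense one, $\tilde O(n^\omega)$, even for real symmetric matrices. We assume nothing about gaps, normality or conditioning. In the same time, the eigenvector matrix and its inverse can be applied to $m^{1/(\omega-1)}$ vectors. This gives high-accuracy algorithms for low-rank approximation, matrix functions and generalized eigenproblems.

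## 1. Introduction

In exact arithmetic, the Lanczos method finds the spectrum of a sparse symmetric matrix in about $n^2$ operations. The exact iterates can be about $n$ bits long, however, and rounding them destroys the guarantee. This leaves open whether sparsity helps at all when one wants the whole spectrum to high accuracy and pays for precision. We show that it does.

### Conventions

Norms are spectral unless marked, and $\log=\log_2$. A *$p$-bit number* is an element of $2^{-p}\mathbb Z[i]$ of modulus at most $2^p$. The notation $\tilde O$ hides factors polylogarithmic in the dimension and the bit length.

Fix $\omega\in(2,3]$ such that $d\times d$ matrices with $p$-bit entries can be multiplied in $\tilde O(d^\omega p)$ bit operations. Every $\omega>9/4$ is admissible [17].

A matrix $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$ has *product cost* $T\ge n$ if, for every $p\ge\log n$ and every vector $x$ with $p$-bit entries, $Ax$ can be computed to within $2^{-p}$ in $\tilde O(Tp)$ bit operations. A matrix with $m$ nonzero entries, given by their binary expansions, has product cost $m+n$.

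### Results

**Theorem 1.** Let $A\in\mathbb C^{n\times n}$ have $\|A\|\le 1$ and product cost $T\le n^{\omega-1}$. Let $0<\varepsilon<1/2$ and $1\le k\le n$, and put
$$\mathcal T=n^2\Big(T^{\frac{\omega-2}{\omega-1}}+k^{\omega-2}\Big)\operatorname{polylog}(n/\varepsilon).$$
A randomized algorithm using $\mathcal T$ bit operations outputs a diagonal matrix $D$ and a data structure. With probability $1-O(1/n)$ there is an invertible matrix $V$, with $\kappa(V)=\|V\|\|V^{-1}\|\le2^{\operatorname{polylog}(n/\varepsilon)}$, such that:

1. $\|A-VDV^{-1}\|\le\varepsilon$.
2. Given any $X\in\mathbb C^{n\times k}$ with $\|X\|\le1$, the data structure returns $VX$ and $V^{-1}X$ to within $\varepsilon/\kappa(V)$ in $\mathcal T$ bit operations.
3. If $A$ is Hermitian, then $D$ is real and $V$ is unitary. In particular, every eigenvalue of $A$ is found to within $\varepsilon$.

The bound is polynomially below $n^\omega$ whenever $T\le n^{\omega-1-\Omega(1)}$ and $k\le n^{1-\Omega(1)}$. For $T=\tilde O(n)$ and $k\le n^{1/(\omega-1)}$, the exponent is $3-1/(\omega-1)$. As $\omega\downarrow9/4$, we obtain all eigenvalues and any $n^{4/5}$ chosen eigenvectors in $n^{11/5+o(1)}\operatorname{polylog}(1/\varepsilon)$ bit operations.

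**Corollary 2.** The following can be done with the same cost and success probability.

**(a) Singular values and low-rank approximation.** Let $B\in\mathbb C^{n\times d}$ have $\|B\|\le1$, at most $T$ nonzero entries, and best rank-$k$ approximation $B_k$. Compute all singular values $\sigma_i$ to within $\varepsilon$, and $Z=[z_1,\dots,z_k]$ with $\|Z^*Z-I\|\le\varepsilon$ and
$$\|B-ZZ^*B\|\le\|B-B_k\|+\varepsilon,\qquad \big|\|B^*z_i\|^2-\sigma_i^2\big|\le\varepsilon .$$
The first inequality also holds in the Frobenius norm.

**(b) Matrix functions.** Let $A$ be Hermitian, and let $f:\mathbb R\to\mathbb C$ satisfy $|f|\le 1$ and have Lipschitz constant $\tau\ge1$. Compute $f(A)X$ to within $\varepsilon$, using $n$ evaluations of $f$. The polylogarithm is now in $n\tau/\varepsilon$. An example is $e^{i\tau A}X$.

**(c) Pencils.** Let $A,B$ have norm at most 1 and product cost $T$, with $\|B^{-1}\|\le\kappa$. Compute the spectrum of a matrix within $\varepsilon$ of $B^{-1}A$. The polylogarithm is now in $n\kappa/\varepsilon$.

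### Previous work

*Eigenproblems.* Banks, Garza-Vargas, Kulkarni and Srivastava [1], building on [5], diagonalize a dense matrix to backward error $\varepsilon$ in $n^\omega\operatorname{polylog}(n/\varepsilon)$ bit operations. See [22] for deterministic Hermitian algorithms. Block Krylov algorithms for the exact characteristic polynomial [10] do not get below $n^\omega$. We know of no earlier algorithm that beats $n^\omega$ for the full spectrum, even for real symmetric matrices with $O(n)$ nonzeros and $\varepsilon=n^{-10}$.

*Linear systems.* Peng and Vempala [18] broke the $n^\omega$ barrier for sparse linear systems. Nie [16] improved their bound to $\tilde O(n^2m^{(\omega-2)/(\omega-1)})$, and Kelner [11] recently reached $\tilde O(mn)$ by $p$-adic lifting. These bounds are for polynomial condition number and accuracy. Each solve treats one shift, so one solve per eigenvalue costs $mn^2\ge n^3$.

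*Low-rank approximation.* Randomized block Krylov iteration uses $\tilde O(k/\sqrt\varepsilon)$ matrix-vector products in exact arithmetic [15, 12]. Chen, Epperly, Meyer, Musco and Rao [3] proved this for every block size, through a least-singular-value bound for Gaussian block Krylov matrices. They asked about finite precision and about cheaper, sparse starting blocks. Corollary 2(a) accounts for all rounding, uses a structured starting block, has no gap dependence, and is polylogarithmic in $1/\varepsilon$.

### Method

As in [6, 18], we take a random block $G$ with about $r$ columns. We compute the moments $G^*A^jG$ for $j\lesssim t=n/r$, to about $t$ bits. This costs about $n^2T/r$. One solve with the resulting block Hankel matrix costs about $n^2r^{\omega-2}$. We extract the entire spectrum for the price of polylogarithmically many such solves.

We use spectral bisection by the sign function [19, 1]. Applied to $A$, its first step would destroy sparsity. We run it on the moment sequences $G^*A^jf(A)G$ instead. These sequences can be multiplied and divided by Hankel solves, and after each split only half as many moments are needed. Recovering eigenvalues from filtered moments is a familiar idea [20]. The recursion and its bit complexity are new.

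Two estimates make this work.

- Lemma 3 bounds the least singular value of the Krylov matrix on each invariant subspace that the recursion visits. The bounds in [18, 16, 3] are for symmetric matrices. Ours allows non-normal matrices, and its proof replaces anti-concentration by a scaling argument in the spirit of [7, 8].
- Our Hankel matrices are singular. Lemma 4 shows that each operation nevertheless loses only an additive $\tilde O(t)$ bits.

## 2. Block Krylov matrices with a fast starting block

Let $n'$ be the least power of two with $n'\ge n$. Take the first $n$ rows of the $\pm1$ Walsh–Hadamard matrix of order $n'$, and multiply each row by an independent random sign. Call the columns $h_1,\dots,h_{n'}$. Each $h_c$ is a vector of independent uniform signs, and for every choice of signs
$$\frac1{n'}\sum_c h_ch_c^*=I. \tag{1}$$
A *Hadamard block* $G\in\{\pm1\}^{n\times b}$ consists of $b$ of these columns, drawn independently and uniformly. Both $G$ and $G^*$ can be applied with $O(n\log n+b)$ additions.

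We use two inequalities from [23].

- **Rademacher series.** Suppose $\Psi_j\in\mathbb C^{d_1\times d_2}$ and $\|\sum\Psi_j\Psi_j^*\|,\|\sum\Psi_j^*\Psi_j\|\le v$. For independent uniform signs $s_j$, $\Pr[\|\sum s_j\Psi_j\|^2\ge R]\le(d_1+d_2)e^{-R/2v}$.
- **Matrix Chernoff.** Take $b$ independent positive semidefinite $N\times N$ matrices, each with mean $I$ and norm at most $R$. Their sum is $\succeq(b/2)I$ except with probability at most $Ne^{-b/8R}$.

**Lemma 3.** Let $\ell\ge\log n$, $\gamma=2^{-\ell}$ and $N\le n$. Let $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_N)$ have $|\lambda_i|\le1$ and $|\lambda_i-\lambda_j|\ge\gamma$ for $i\ne j$. Let $W\in\mathbb C^{N\times n}$ have all $N$ singular values in $[\gamma,1/\gamma]$. Let $t\le r\le n$ be integers with $tr>N$, and let $G$ be a Hadamard block with $b\ge400r\ln^2n$ columns. Then, with probability $1-O(n^{-3})$,
$$K=[\,WG,\ \Lambda WG,\ \dots,\ \Lambda^{t-1}WG\,]\quad\text{satisfies}\quad\sigma_N(K)\ge2^{-O(t\ell)}.$$

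*Proof.* **Step 1: polynomials.** Identify $q\in\mathbb C^t$ with a polynomial of degree less than $t$. Put $B_q=q(\Lambda)W$ and $\beta=\gamma(\gamma/2)^{t-1}/t$. For every unit vector $q$,
$$\|B_q\|_F^2\le tN/\gamma^2,\quad\text{and $B_qB_q^*$ has at most $t-1$ eigenvalues below }\beta^2. \tag{2}$$

The first claim follows from $|q(\lambda_i)|^2\le t$. For the second, the Lagrange basis polynomials for any $t$ of the nodes have coefficient $\ell_1$-norm at most $(2/\gamma)^{t-1}$. If $|q|<\beta/\gamma$ at $t$ nodes, interpolation would give $\|q\|_1<1$, which is false. Now use $B_qB_q^*\succeq\gamma^2q(\Lambda)q(\Lambda)^*$.

**Step 2: scaling.** For $x\in\mathbb C^n$ let $\Phi(x)=[Wx,\Lambda Wx,\dots,\Lambda^{t-1}Wx]$, and let $\Phi_j=\Phi(e_j)$. For Hermitian $Q\in\mathbb C^{t\times t}$ put
$$M(Q)=\sum_{j=1}^n\Phi_jQ\Phi_j^*.$$
Then $M(qq^*)=B_qB_q^*$ and $M(I)\succeq WW^*\succeq\gamma^2I$. Set $\mu=\beta^2\gamma^2/(2tN)\le1/2$. Let $Q$ minimize
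$$F(Q)=\ln\det M(Q)-r\ln\det Q$$
over the compact set $\mu I\preceq Q\preceq I$. We claim that $Q\succeq2\mu I$.

Write $Q=\sum_{a=1}^t\mu_aq_aq_a^*$ with orthonormal $q_a$. Put $M=M(Q)$, $B_a=B_{q_a}$ and
$$w_a=\mu_a\operatorname{tr}(M^{-1}B_aB_a^*).$$
Then $\sum_aw_a=N$ and $\mu_a\,\partial F/\partial\mu_a=w_a-r$. If $\mu_a<1$, we are free to increase $\mu_a$, so minimality gives $w_a\ge r$. Since $tr>N$, some $\mu_a$ equals 1. Thus $M\succeq B_aB_a^*$ for that index, and by (2), $M$ has at most $t-1$ eigenvalues below $\beta^2$.

Now take any $a$ with $\mu_a<1$, and expand the trace defining $w_a$ in an eigenbasis of $M$. Every term is at most 1, because $\mu_aB_aB_a^*\preceq M$. The eigenvalues that are at least $\beta^2$ contribute at most $\mu_a\|B_a\|_F^2/\beta^2$ in total. Therefore
$$t\le r\le w_a\le t-1+\frac{\mu_a\,tN}{\beta^2\gamma^2}.$$
This gives $\mu_a\ge2\mu$ and proves the claim.

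Consequently $Q-sqq^*$ is feasible for every $q$ and all small $s>0$. Differentiating $F$ in these directions gives $\sum_j\Phi_j^*M^{-1}\Phi_j\preceq rQ^{-1}$. Define $\Psi(x)=M^{-1/2}\Phi(x)Q^{1/2}$ and $\Psi_j=\Psi(e_j)$. Then
$$\sum_j\Psi_j\Psi_j^*=I_N,\qquad\sum_j\Psi_j^*\Psi_j\preceq rI_t. \tag{3}$$

**Step 3: sampling.** We follow the standard analysis of the subsampled Hadamard transform [24]. Put $R=12r\ln n$. By (3) and the Rademacher bound, $\|\Psi(h_c)\|^2\le R$ for all $c$, except with probability at most $4n^{-4}$. Fix row signs for which this holds.

By (1) and (3), the columns $g_i$ of $G$ give independent matrices $\Psi(g_i)\Psi(g_i)^*$ with mean $I$. By matrix Chernoff, their sum is $\succeq(b/2)I$ except with probability at most $n^{-3}$. Since $Q\preceq I$,
$$KK^*=\sum_i\Phi(g_i)\Phi(g_i)^*\succeq\sum_i\Phi(g_i)Q\Phi(g_i)^*\succeq\tfrac b2M\succeq\mu\gamma^2I .$$
Finally, $\mu\gamma^2=2^{-O(t\ell)}$. ∎

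The matrix $Q$ is used only in this proof and is never computed.

## 3. Computing with singular block Hankel matrices

For a square matrix $H$ and $\eta>0$, define
$$R_\eta(H)=(\eta^2I+H^*H)^{-1}H^*,\qquad\rho_\eta(H)=\sum_i\frac{\sigma_i(H)^2}{\sigma_i(H)^2+\eta^2}.$$
These stand in for the pseudoinverse $H^+$ and the rank. The pseudoinverse is discontinuous, but the products we need are stable.

**Lemma 4.** Suppose $X=XH^+H$, $Y=HH^+Y$, and $\|X\|,\|Y\|,\|H^+\|\le\Gamma$ with $\Gamma\ge1$. If $\tilde X,\tilde H,\tilde Y$ are within $\delta$ of $X,H,Y$, then
$$\|\tilde XR_\delta(\tilde H)\tilde Y-XH^+Y\|\le8\Gamma^4\delta .$$

*Proof.* Let $R=R_\delta(\tilde H)$. The singular value decomposition of $\tilde H$ gives
$$\|R\|\le\frac1{2\delta},\qquad\|\tilde HR\|,\|R\tilde H\|\le1,\qquad\|\tilde HR\tilde H-\tilde H\|\le\frac\delta2 .$$
Put $X_0=XH^+$ and $Y_0=H^+Y$. They have norm at most $\Gamma^2$, and $X_0HY_0=XH^+Y$. By hypothesis, $\tilde X=X_0\tilde H+E_1$ and $\tilde Y=\tilde HY_0+E_2$ with $\|E_1\|,\|E_2\|\le2\Gamma^2\delta$. The error is therefore
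$$X_0(\tilde HR\tilde H-H)Y_0+X_0\tilde HRE_2+E_1R\tilde HY_0+E_1RE_2 .$$
Its norm is at most $(\tfrac32+2+2+2)\Gamma^4\delta$. ∎

The next lemma uses the divide-and-conquer inversion of Morf and Bitmead–Anderson [14, 2], in the compression-free form of Cardinal and Jeannerod–Mouilleron [9]. A related finite-precision solver appears in [18]. We give a proof because we need a cost nearly linear in the bit length, with no assumption on minors.

**Lemma 5.** Let $H$ be block Hankel with $t\times t$ blocks of order $b$, and let $Y$ have $O(b)$ columns. Suppose $\eta>0$ and all entries are $p$-bit numbers, where $p\ge\log(2tb)$. In $\tilde O(tb^\omega p)$ bit operations one can compute $HY$ exactly, and $R_\eta(H)Y$ and $\rho_\eta(H)$ to within $2^{-p}$.

*Proof.* Multiplying a block Hankel or block Toeplitz matrix by a block column is a product of polynomial matrices of degree $O(t)$. Kronecker substitution turns this into $O(1)$ products of integer matrices of order $O(b)$ with $O(tp)$-bit entries. This gives $HY$.

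**Reduction to an accretive matrix.** Write $\operatorname{Re}C=(C+C^*)/2$. For $0<a\le1$, call $C$ *$a$-accretive* if $\operatorname{Re}C\succeq aI$ and $\operatorname{Re}C^{-1}\succeq aI$. This implies $\|C\|,\|C^{-1}\|\le1/a$.

Reverse the block columns of $H$ to obtain a block Toeplitz matrix $\Theta$, and set
$$C=\begin{pmatrix}\eta I&\Theta\\-\Theta^*&\eta I\end{pmatrix}.$$
The lower left block of $C^{-1}$ is $R_\eta(\Theta)$, which is $R_\eta(H)$ with its block rows reversed. Also $\rho_\eta(H)=tb-\frac\eta2\operatorname{tr}C^{-1}$.

We have $\operatorname{Re}C=\eta I$ and $\operatorname{Re}C^{-1}=\eta C^{-1}C^{-*}$, so $C$ is $2^{-O(p)}$-accretive. After a simultaneous permutation of rows and columns, $C$ is block Toeplitz with blocks of order $d=2b$.

**Generators.** On $u$ blocks of order $d$, let $Z$ be the block down-shift and let $\Omega_u=(I+Z)(I-Z)^{-1}=I+2Z+2Z^2+\cdots$. For every $C$,
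$$(I-Z)(\Omega_uC+C\Omega_u^*)(I-Z)^*=2(C-ZCZ^*).$$
So for any $X,Y\in\mathbb C^{ud\times2d}$, the equation $\Omega_uC+C\Omega_u^*=XY^*$ has the unique solution
$$C=\tfrac12\sum_{j<u}Z^j(I-Z)XY^*(I-Z)^*(Z^*)^j. \tag{4}$$
We call $X,Y$ *generators* of $C$. For our block Toeplitz matrix, $C-ZCZ^*$ is supported on the first block row and column. Exact $O(p)$-bit generators are therefore obtained by prefix sums.

Formula (4) gives $\|C\|\le2u\|X\|\|Y\|$ and expresses $C$ as a product of two block triangular Toeplitz matrices. Hence $C$, $C^*$ and their submatrices can be applied to $O(d)$ columns in $\tilde O(ud^\omega p)$ bit operations. The trace of (4) takes $O(ud^2)$ arithmetic operations.

Multiplying the defining equation on both sides by $C^{-1}$ shows that $C^{-1}$ also has the form (4), with $Z^*$ in place of $Z$ and with generators $C^{-1}X$ and $C^{-*}Y$. It suffices to compute these two matrices to within $2^{-cp}$, for a suitable constant $c$.

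**Exact recursion.** Split the $u$ blocks into halves of sizes $u_1,u_2$. Define
$$E=\begin{pmatrix}-C_{21}C_{11}^{-1}&I\end{pmatrix},\qquad F=\begin{pmatrix}-C_{11}^{-1}C_{12}\\I\end{pmatrix},\qquad\hat C=C_{22}-C_{21}C_{11}^{-1}C_{12}.$$
Then $EC=(0\ \ \hat C)$, $CF=\binom0{\hat C}$, and
$$C^{-1}=\operatorname{diag}(C_{11}^{-1},0)+F\hat C^{-1}E. \tag{5}$$
Because $\Omega_u$ is block lower triangular, the leading $u_1$ blocks of $X,Y$ generate $C_{11}$. For the same reason,
$$E(\Omega_uC+C\Omega_u^*)F=\Omega_{u_2}\hat C+\hat C\Omega_{u_2}^*,$$
so $EX$ and $F^*Y$ generate $\hat C$.

The condition $\operatorname{Re}C\succeq aI$ passes to principal submatrices. It also passes to Schur complements, since $\hat C=F^*CF$ and $F^*F\succeq I$. Inversion exchanges principal submatrices and Schur complements. Hence $C_{11}$ and $\hat C$ are $a$-accretive whenever $C$ is.

**Rounded recursion.** A call receives exact generators, of norm at most $M\ge1$, of an $a$-accretive matrix $C$. It must return $C^{-1}X$ and $C^{-*}Y$ to within a tolerance $\xi\le1$. Put $\nu=2udM/a$ and $\xi'=\xi\nu^{-c'}$, for a large absolute constant $c'$.

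1. Recurse on $C_{11}$ with tolerance $\xi'$. Through (4), this represents $C_{11}^{-1}$ to within $\nu^{O(1)}\xi'$.
2. Use this to approximate $EX$ and $F^*Y$, and round to accuracy $\xi'$. The rounded matrices are exact generators of some $C'$ with $\|C'-\hat C\|\le\nu^{O(1)}\xi'$. Since $\|\hat C^{-1}\|\le1/a$, also $\|C'^{-1}-\hat C^{-1}\|\le\nu^{O(1)}\xi'$. So $C'$ is $(a/2)$-accretive, and its generators have norm at most $3M/a^2$.
3. Recurse on $C'$ with tolerance $\xi'$.
4. Apply the resulting approximation of (5) to $X$, and its adjoint to $Y$. Round to accuracy $\xi'$.

These steps use a fixed number of sums and products of matrices of norm $\nu^{O(1)}$. The final error is thus $\nu^{O(1)}\xi'\le\xi$. Both recursive calls get the same tolerance, because the second is asked only to invert its own exact input $C'$.

When $u=1$, form $C=XY^*/2$ explicitly. Invert it by the same four steps on explicit matrices, halving the order down to scalars and rounding the Schur complement itself in step 2. The error bounds are the same.

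The total depth is $O(\log(2tb))$. At depth $j$ the parameters satisfy
$$\log(1/a)=O(p+j),\qquad\log M=O((j+1)(p+j)),\qquad\log(1/\xi)=O((j+1)^2(p+j)).$$
So all numbers have $\tilde O(p)$ bits, and each level of the recursion costs $\tilde O(tb^\omega p)$. ∎

## 4. Spectral bisection on moments

**Proposition 6.** Let $\ell\ge\log n$ be an integer exceeding a suitable absolute constant. Suppose $A=U\Lambda U^{-1}$ has product cost $T$, with $\Lambda=\operatorname{diag}(\lambda_i)$ and
$$\|A\|\le1,\qquad\|U\|,\|U^{-1}\|\le2^\ell,\qquad|\lambda_i-\lambda_j|\ge2^{-\ell}\quad(i\ne j). \tag{6}$$
Let $r$ be an integer with $\sqrt{2n}\le r\le n$. With probability $1-O(n^{-2})$, all eigenvalues can be computed to within $2^{-\ell^2}$ in
$$\tilde O\big(\ell^4n^2(T/r+r^{\omega-2})\big)$$
bit operations. The computation fixes an eigenvector matrix $V$ with $\|V\|,\|V^{-1}\|\le2^{O(\ell)}$, which is unitary if $A$ is Hermitian. For any $X$ with at most $r$ columns and $\|X\|\le1$, both $VX$ and $V^{-1}X$ can then be computed with the same accuracy and cost.

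The proof occupies the rest of this section.

### 4.1 The tree

Let $h=2^{-5\ell}$. Choose $\zeta\in\mathbb C$ with real and imaginary parts independent and uniform among the multiples of $h$ in $[0,1/2)$. Choose $\tau_0$ uniformly among the multiples of $2^{-8\ell}$ in $[0,h)$. Put $x_i=\operatorname{Re}(\zeta\lambda_i)\in(-1,1)$. With probability $1-O(n^{-2})$,
$$|x_i-x_j|>h\quad(i\ne j),\qquad\operatorname{dist}(x_i,\tau_0+h\mathbb Z)\ge2^{-8\ell}. \tag{7}$$

Indeed, one coordinate of $\lambda_i-\lambda_j$ has modulus at least $2^{-\ell-1}$. So $|x_i-x_j|\le h$ confines one coordinate of $\zeta$, given the other, to an interval of length $2^{\ell+2}h$. This has probability $O(2^{-4\ell})$. For each $i$, at most two of the $2^{3\ell}$ choices of $\tau_0$ violate the second condition. A union bound gives (7).

Build a binary tree of index sets with root $[n]$. A node $S$ of size $N>1$ splits into the $\lfloor N/2\rfloor$ indices with largest $x_i$ and the rest. The algorithm has to discover this tree, but the tree depends only on $A$ and $\zeta$.

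For a node $S$ of size $N$ put
$$r_S=\min(r,2N),\qquad t_S=\lceil2N/r_S\rceil,\qquad b_S=\lceil400r_S\ln^2n\rceil .$$
Then $t_S\le r_S$ and $2N\le t_Sr_S\le4N$. None of these parameters increases from parent to child. Write $t=O(n/r)$ and $b=\tilde O(r)$ for their values at the root.

Draw a Hadamard block $G$ with $b$ columns, independently of $\zeta$. Let $G_S$ be its first $b_S$ columns. Let $U_S$ be the columns of $U$, and $W_S$ the rows of $U^{-1}$, indexed by $S$. Define
$$K_S=\big[\,W_SG_S,\ \dots,\ \Lambda_S^{t_S-1}W_SG_S\,\big],\qquad L_S=\begin{pmatrix}G_S^*U_S\\\vdots\\G_S^*U_S\Lambda_S^{t_S-1}\end{pmatrix}.$$
Apply Lemma 3 to $K_S$ and to $L_S^*$ at each of the $2n-1$ nodes. With probability $1-O(n^{-2})$,
$$\sigma_N(K_S),\ \sigma_N(L_S)\ge2^{-O(t_S\ell)}\quad\text{for all }S. \tag{8}$$
We always have $\|K_S\|,\|L_S\|\le2^{O(\ell)}$. Assume (7) and (8). The rest of the argument is deterministic.

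### 4.2 The moment algebra

For a function $f$ on $\{\lambda_i:i\in S\}$, define
$$H_S[f]=L_Sf(\Lambda_S)K_S .$$
This matrix is block Hankel and is linear in $f$. By (8), $L_S$ has full column rank and $K_S$ has full row rank. If $g$ has no zeros, it follows that $H_S[g]^+=K_S^+g(\Lambda_S)^{-1}L_S^+$. Hence
$$K_S\,H_S[g]^+L_S=g(\Lambda_S)^{-1},\qquad H_S[f_1]\,H_S[g]^+H_S[f_2]=H_S[f_1f_2/g]. \tag{9}$$

A block Hankel matrix is determined by its first and last block columns. So the product in (9) requires applying $H_S[g]^+$, and then $H_S[f_1]$, to only $2b_S$ columns.

Let $S'$ be a child of $S$, with indicator function $\chi_{S'}$. Let $J_{S'}$ select the first $b_{S'}$ coordinates in each of the first $t_{S'}$ blocks. Directly from the definitions,
$$H_{S'}[f]=J_{S'}\,H_S[f\chi_{S'}]\,J_{S'}^*. \tag{10}$$

### 4.3 The algorithm

We first describe the operations and treat their errors in §4.4. Each node receives $H_S[1]$ and $H_S[z]$, where $z$ is the identity function. At the root, their blocks are the moments $G^*A^jG$ for $0\le j<2t$.

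**Filtering.** For $\tau\in(\tau_0+h\mathbb Z)\cap[-2,2]$, set
$$f_0=\zeta z-\tau,\qquad f_{j+1}=\tfrac12(f_j+1/f_j).$$
By (9),
$$H_S[f_{j+1}]=\tfrac12\big(H_S[f_j]+H_S[1]\,H_S[f_j]^+H_S[1]\big).$$

Consider an eigenvalue at which $\operatorname{Re}f_0>0$; the other case is symmetric. Put $w=(f_0-1)/(f_0+1)$. Since $|f_0|\le3$, (7) gives
$$1-|w|^2=\frac{4\operatorname{Re}f_0}{|f_0+1|^2}\ge2^{-8\ell-2}.$$
By induction, $f_j=(1+w^{2^j})/(1-w^{2^j})$. Therefore, at every eigenvalue,
$$2^{-9\ell}\le|f_j|\le2^{9\ell},\qquad|f_{13\ell}-\operatorname{sign}\operatorname{Re}f_0|\le2^{9\ell}\exp(-2^{5\ell-3}). \tag{11}$$
We use $H_S[(1+f_{13\ell})/2]$ as our approximation to $H_S[\chi]$, where $\chi$ is the indicator of $\{i\in S:x_i>\tau\}$.

**Splitting.** The rank of $H_S[\chi]$ is $\#\{i\in S:x_i>\tau\}$. By (7), this count falls from $N$ to 0 along the grid in steps of at most one. Binary search finds a $\tau$ with count $\lfloor N/2\rfloor$ in $O(\ell)$ trials. The indicators of the two children are then $\chi$ and $1-\chi$. Compute $H_S[z\chi_{S'}]$ for each child by (9), and pass down the submatrices (10). Store $H_S[1]$ and both matrices $H_S[\chi_{S'}]$.

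**Leaves.** For $S=\{i\}$ we have $t_S=1$ and $H_S[f]=f(\lambda_i)\,G_S^*\Pi_iG_S$, where $\Pi_i=U_SW_S$ is the spectral projector. Choose an entry $(\alpha,\beta)$ of $H_S[1]$ with largest computed modulus. If $A$ is Hermitian, then $H_S[1]\succeq0$, and we choose among the diagonal entries.

Let $s_i=g_\alpha^*\Pi_ig_\beta$ be the true value of this entry, where $g_\alpha,g_\beta$ are columns of $G$. By (8) with $t_S=1$, and the accuracy proved below, $2^{-O(\ell)}\le|s_i|\le2^{O(\ell)}$. We recover $\lambda_i$ and define its eigenvector by
$$\lambda_i=H_S[z]_{\alpha\beta}/s_i,\qquad v_i=\Pi_ig_\beta/\sqrt{|s_i|}.$$
Let $V=[v_1,\dots,v_n]$. Since $|s_i|\le\sqrt n\,\|\Pi_ig_\beta\|$, we have $2^{-O(\ell)}\le\|v_i\|\le2^{O(\ell)}$. So $V$ is a column scaling of $U$ with $\|V\|,\|V^{-1}\|\le2^{O(\ell)}$. In the Hermitian case $s_i=\|\Pi_ig_\beta\|^2$, and $V$ is unitary.

**Applying $V$ and $V^{-1}$.** For a matrix $X$ with $n$ rows, put $Y_S=L_SW_SX$. The first identity in (9) gives
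$$Y_{S'}=J_{S'}H_S[\chi_{S'}]\,H_S[1]^+\,Y_S, \tag{12}$$
$$Y_S=\sum_{S'\text{ child of }S}H_S[\chi_{S'}]J_{S'}^*\,H_{S'}[1]^+\,Y_{S'}, \tag{13}$$
$$X=[G,AG,\dots,A^{t-1}G]\;H_{[n]}[1]^+\,Y_{[n]}. \tag{14}$$
For (13), note that $H_S[\chi_{S'}]J_{S'}^*$ equals the $S'$-columns of $L_S$ times $K_{S'}$. For (14), note that $[G,\dots,A^{t-1}G]=UK_{[n]}$.

At the root, the blocks of $Y_{[n]}$ are $G^*A^jX$. At a leaf,
$$Y_{\{i\}}=|s_i|^{-1/2}\,H_{\{i\}}[1]e_\beta\cdot(\text{row $i$ of }V^{-1}X). \tag{15}$$
To compute $V^{-1}X$, start at the root, descend by (12), and read the answer from row $\alpha$ of (15). To compute $VX$, use these identities with $VX$ in place of $X$: start from (15), ascend by (13), and finish with (14) and Horner's rule.

### 4.4 Precision

Let $\Gamma=2^{ct\ell}$, where $c$ is a large absolute integer. By (8), we can choose $c$ so that $\Gamma$ exceeds all of
$$100tb,\quad2^{9\ell}\|L_S\|\|K_S\|,\quad2^{9\ell}\|L_S^+\|\|K_S^+\|,\quad\|Y_S\|,\quad\|[G,\dots,A^{t-1}G]\| .$$

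Apart from the initial moments, the rank computations and the scalar work at the leaves, every operation has one of two forms. It is either a linear combination with bounded coefficients or a product $X_1H_S[g]^+X_2$.

In each such product, $X_1$ has $K_S$ as a right factor and $X_2$ has $L_S$ as a left factor. The function $g$ is either 1 or one of the $f_j$ in (11). So Lemma 4 applies with this $\Gamma$.

Fix a precision $P\ge\log\Gamma$, chosen below, and round stored entries to multiples of $2^{-2P}$. Suppose the operands have a known error bound $\delta\in[2^{-P},1]$, a power of two. Replace the pseudoinverse by $R_\delta$ and apply it using Lemma 5 with $p=O(P)$. By Lemma 4, the product has error at most $11\Gamma^4\delta$, including solver error and rounding.

When the result is block Hankel, we rebuild it from its first and last block columns. This keeps it exactly block Hankel and multiplies the error by at most $2t$. Thus **each operation multiplies the error bound by at most $\Gamma^5$**. The scalar operations at the leaves have condition $2^{O(\ell)}$ and obey the same bound.

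Different trials of a binary search interact only through exact integer counts. So every computed quantity, including those in (12)–(15), ends a chain of at most $\Delta$ dependent operations, for some $\Delta$ with $\ell\le\Delta=O(\ell\log n)$. Set
$$P=10\Delta\log\Gamma=O(t\ell^2\log n),$$
and compute the root matrices to within $2^{-P}$.

Since $P=O(2^\ell\ell^3)$ and $\ell$ is large, the truncation error in (11) is below $2^{-2P}$. Using $(1+f_{13\ell})/2$ for $\chi$ therefore adds at most $2^{-P}$ to the error, and we count this as one more operation. By induction, every error is at most
$$\Gamma^{5\Delta}2^{-P}=\Gamma^{-5\Delta}\le\Gamma^{-3}2^{-\ell^2}. \tag{16}$$

The induction also requires exact ranks. The nonzero singular values of $H_S[\chi]=L_S\chi(\Lambda_S)K_S$ are at least $1/\Gamma$. By (16), the computed matrix $\tilde H$ has that many singular values above $1/(2\Gamma)$, and the rest are at most $\Gamma^{-3}$. With $\eta=\Gamma^{-2}$,
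$$|\rho_\eta(\tilde H)-\operatorname{rank}H_S[\chi]|\le4tb\,\Gamma^{-2}<1/4 .$$
So rounding the value given by Lemma 5 yields the rank. The algorithm follows the tree of §4.1 exactly, and its outputs have the accuracy (16).

### 4.5 Cost

The root moments take $O(tb)=\tilde O(n)$ products with $A$ and $G^*$ at precision $O(P)$. Errors in successive products only add, because $\|A\|\le1$. Forming $Y_{[n]}$ or evaluating Horner's rule takes $O(tr)=O(n)$ further products. The total cost of these steps is
$$\tilde O(nTP)=\tilde O(\ell^2n^2T/r).$$

A node of size $N$ makes $O(\ell^2)$ calls to Lemma 5. Each costs
$$\tilde O(t_Sb_S^\omega P)=\tilde O(Nr^{\omega-1}P).$$
In (12)–(14) we process the columns in $O(r/r_S)$ batches. This costs $\tilde O(Nr\,r_S^{\omega-2}P)$, which is again $\tilde O(Nr^{\omega-1}P)$.

The node sizes on each of the $O(\log n)$ levels sum to at most $n$. The whole tree therefore costs
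$$\tilde O(\ell^2nr^{\omega-1}P)=\tilde O(\ell^4n^2r^{\omega-2}).$$
If (7) or (8) fails, we stop when this budget is exhausted. This proves Proposition 6. ∎

## 5. Proofs of the main results

### Proof of Theorem 1

We choose a random matrix $E$ with $\|E\|\le\varepsilon/2$ and $n\operatorname{polylog}(n/\varepsilon)$ nonzero entries, such that $(A+E)/2$ satisfies (6) with $\ell=\operatorname{polylog}(n/\varepsilon)$. All of this will hold with probability $1-O(1/n)$. Let $\theta$ be the largest power of two not exceeding $\varepsilon/(8n^2)$.

**Hermitian $A$.** Let $E$ be diagonal, with independent entries uniform in $[-\theta,\theta]$. Minami's estimate [13], in the form valid for arbitrary Hermitian $A$ [4], says that a fixed interval $I$ contains two eigenvalues of $A+E$ with probability $O((n|I|/\theta)^2)$.

Cover $[-2,2]$ by $O(1/\gamma)$ intervals of length $2\gamma$ that overlap by half. The minimum gap is then below $\gamma$ with probability $O(n^2\gamma/\theta^2)$. Take $\gamma=\theta^2/n^3$ and a unitary $U$. This gives $\ell=O(\log(n/\varepsilon))$.

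**General $A$.** We use the theorem of Shah, Srivastava and Zeng [21, Theorem 1.1]. Let $\mathcal N$ have independent entries, each a standard complex Gaussian with probability $\rho$ and zero otherwise. Suppose
$$[\log n\cdot\log(2\|M\|+n)]^3\le n\rho\le\sqrt n,$$
and put $q=\lceil3\log n/(2\log(n\rho))\rceil$. Then, with probability $1-O(n^{-q})$, the matrix $M+\mathcal N$ has eigenvector condition number at most $(2\|M\|+n)^{15q}$ and eigenvalue gaps at least $(2\|M\|+n)^{-15q}$.

Apply this to $M=A/\theta$, with $\rho$ the least power of two satisfying $n\rho\ge[\log n\cdot\log(2/\theta+n)]^3$. Put $E=\theta\mathcal N$. By the Markov and Chebyshev inequalities, with probability $1-O(1/n)$ we have $\|\mathcal N\|_F\le n^2$ and $\mathcal N$ has at most $2n^2\rho$ nonzero entries. This gives $\ell=O(\log n\cdot\log(n/\varepsilon))$.

If this $\rho$ violates $n\rho\le\sqrt n$, then $n\le\operatorname{polylog}(n/\varepsilon)$ and we can afford a dense perturbation. Let $E$ have independent complex Gaussian entries of variance $\theta^2/n$. By [1, Theorem 1.4], with probability $1-O(1/n)$ we have $\|E\|\le4\theta$, eigenvector condition number at most $n^2/\theta$, and gaps at least $\theta^4/n^5$.

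**Conclusion.** The algorithm reads only $O(P)$ digits of each nonzero entry of $E$. These can be sampled in $\tilde O(P)$ bit operations with failure probability $2^{-P}$, using the Box–Muller formula for Gaussians. So, at the precision used, $(A+E)/2$ has product cost $T\operatorname{polylog}(n/\varepsilon)$.

Apply Proposition 6 to $(A+E)/2$, with $\ell\ge\log(1/\varepsilon)$ and
$$r=\max\big\{k,\ \lceil T^{1/(\omega-1)}\rceil,\ \lceil\sqrt{2n}\rceil\big\}\le n .$$
Since $\omega\le3$ and $T\ge n$, we have $r=O(k+T^{1/(\omega-1)})$. The cost is therefore $\mathcal T$.

Let $D$ contain twice the computed eigenvalues, taking real parts in the Hermitian case. Since $\kappa(V)\le2^{O(\ell)}$ and $\ell$ is large,
$$\|A-VDV^{-1}\|\le\|E\|+2\kappa(V)2^{-\ell^2}\le\varepsilon,$$
and $2^{-\ell^2}\le\varepsilon/\kappa(V)$. ∎

### Proof of Corollary 2

**(a)** The matrix $BB^*$ has product cost $O(T)$. Apply Theorem 1 to it with accuracy $\varepsilon'=(\varepsilon/10n)^2$, and sort the entries $d_i$ of $D$ in decreasing order. Weyl's inequality gives $|d_i-\sigma_i^2|\le\varepsilon'$. Hence $\sqrt{\max(d_i,0)}$ is within $\sqrt{\varepsilon'}$ of $\sigma_i$.

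Let $Z$ be the first $k$ columns of $V$. Compress $BB^*$ and $VDV^*$ to the orthogonal complement of the range of $Z$, and take norms and traces. This gives
$$\|B-ZZ^*B\|^2\le\sigma_{k+1}^2+2\varepsilon',\qquad\|B-ZZ^*B\|_F^2\le\sum_{i>k}\sigma_i^2+2n\varepsilon'.$$
Also $|z_i^*BB^*z_i-\sigma_i^2|\le2\varepsilon'$. The data structure returns $Z$ to within $\varepsilon'$. This changes each quantity in the statement by at most $3\sqrt n\,\varepsilon'$.

**(b)** For Hermitian $A,A'$ we have $\|f(A)-f(A')\|_F\le\tau\|A-A'\|_F$. To see this, write both differences with rows in an eigenbasis of $A$ and columns in an eigenbasis of $A'$, and compare entries. Apply Theorem 1 with accuracy $\varepsilon/(10n\tau)$, and return $Vf(D)V^{-1}X$.

**(c)** Let $C=B^{-1}A$, and let $\theta$ be the largest power of two not exceeding $\varepsilon/(25\kappa^3)$. Define
$$M=\begin{pmatrix}0&I\\A/\theta&-B/\theta\end{pmatrix},\qquad Q=\begin{pmatrix}I&0\\C&I\end{pmatrix},\qquad\text{so that}\qquad Q^{-1}MQ=\begin{pmatrix}C&I\\-C^2&-C-B/\theta\end{pmatrix}.$$
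Apply Theorem 1 to $\theta M/4$, which has product cost $O(T)$, with accuracy $\theta^2/(16\kappa^2)$. After rescaling, the output is the exact spectrum of a block matrix $(N_{ij})$ within $\theta$ of $Q^{-1}MQ$. Its blocks satisfy
$$\|N_{11}\|\le2\kappa,\qquad\|N_{12}\|\le2,\qquad\|N_{21}\|\le2\kappa^2,\qquad\|N_{22}^{-1}\|\le2\theta\kappa .$$

The map $X\mapsto N_{22}^{-1}(XN_{11}+XN_{12}X-N_{21})$ sends the unit ball into the ball of radius $12\theta\kappa^3<1$. By Brouwer's theorem it has a fixed point $X$. The graph of $X$ is an invariant subspace, so the spectrum is the union of the spectra of $N_{11}+N_{12}X$ and $N_{22}-XN_{12}$.

The first matrix is within $25\theta\kappa^3\le\varepsilon$ of $C$, so its eigenvalues have modulus at most $\kappa+1$. The eigenvalues of the second have modulus at least $1/(2\theta\kappa)-2>\kappa+1$. Return the $n$ computed eigenvalues of smallest modulus. ∎

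## 6. What remains open

The algorithm uses words of about $n/r$ bits, so it does not establish stability of Lanczos at machine precision. It writes down $n^{1-\delta}$ eigenvectors in less than matrix multiplication time for every fixed $\delta>0$, but not all $n$ of them. It also does not reach $\tilde O(nT)$, the bound Kelner obtained for a single sparse linear system.
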